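\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\hH}{\hat H}
\newcommand{\hp}{\hat\psi}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
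\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\trunc}{trunc}
\DeclareMathOperator{\dist}{dist}

\title[An Area Law for Chain Molecules]{An Area Law and Quasi-Polynomial Complexity for the Electronic Schr\"odinger Equation of Chain Molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The electronic ground state of a molecule in $\R^3$ with full Coulomb interaction is shown to satisfy an area law, provided that the nuclei lie in a tube with bounded charge per unit length and that the ground state is nondegenerate with a spectral gap. The bound is independent of the number $N$ of electrons and involves no discretization. In an explicit orbital basis, the exact wavefunction is approximated to $H^1$-error $\varepsilon$ by block-sparse matrix product states whose ranks are quasi-polynomial in $N$, the length of the molecule and $1/\varepsilon$. A deterministic solver is constructed that finds such approximations at quasi-polynomial cost, without an initial guess.
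\end{abstract}

\maketitle

\section{Introduction}

The central problem of wavefunction methods in quantum chemistry is to approximate the lowest antisymmetric eigenfunction $\psi$ of
\begin{equation}\label{eq:H}
 H=H_N=\sum_{i=1}^N\bigl(-\Delta_i-V(x_i)\bigr)+\sum_{i<i'}\frac1{|x_i-x_{i'}|},\qquad V(x)=\sum_a\frac{Z_a}{|x-R_a|},
\end{equation}
where $x_i\in\R^3$, and where $Z_a>0$ and $R_a$ are the charges and positions of the nuclei. With $K$ orbitals, this leads to a tensor of occupation numbers of order $K$. For long insulating molecules, computations show that this tensor is close to a \emph{matrix product state} (MPS) of moderate ranks; see, for instance, \cite{HCC}.

Bachmayr, G\"otte and Pfeffer \cite{BGP} characterize the block structure that a fixed particle number imposes on MPS, and they develop the operations on it that are needed for eigensolvers with guaranteed convergence. Such a solver is given by Bachmayr, Kr\"amer and Pfeffer \cite{BKP}. It converges from sufficiently good starting values, with ranks comparable to those of best approximations. Whether MPS actually overcome the curse of dimensionality for \eqref{eq:H} thus depends on two further questions. How large are the ranks of best approximations as $N$ and $K$ grow? And can these approximations be found without a good starting value?

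For lattice models, much is known. Ground states of gapped chains with bounded short-range interactions satisfy an \emph{area law}, that is, their entanglement entropy is bounded independently of the length \cite{Hastings,AKLV}, and they can be computed in polynomial time \cite{LVV}. For interactions decaying like $r^{-\alpha}$ with $\alpha>2$, an area law is proved in \cite{KS} and polynomial rank bounds in \cite{Kim}. There are also area laws for bosonic and gauge chains \cite{Abr,KKboson}, entropy bounds for slowly decaying interactions that are scaled down with the system size \cite{KKcoll}, and a recent preprint on finite-range interactions in two dimensions \cite{OAI}. In numerical analysis, rank bounds are available for couplings of low Kronecker rank or of nearest-neighbor type \cite{KU,Ali}.

None of these results applies to \eqref{eq:H}. The Coulomb potential is not even summable along a chain, and the repulsion between the two halves of a molecule is of order $N$. Moreover, the kinetic energy couples adjacent regions by an unbounded operator, the potentials are singular, and the electrons are neither confined to the chain nor limited in their local number. Results for \eqref{eq:H} based on mixed regularity \cite{Ys,GH} yield convergence rates that essentially do not deteriorate with $N$, but with constants that depend on $N$.

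In this work, we answer both questions for the operator \eqref{eq:H} itself. We assume that the nuclei lie in a tube of radius $b$ with charge at most $Z$ per unit length, and that the ground state is nondegenerate with gap $\gamma$. We prove the following, with absolute constants $c$.
\begin{enumerate}[(i)]
\item Across each plane perpendicular to the tube, $\psi$ can be approximated to error $\varepsilon$ with rank $\exp(C\log^{12}(e/\varepsilon))$, and its entanglement entropy is at most $C$. Here $C$ is polynomial in $Z$, $b$, $1/\gamma$ and independent of $N$ (Theorem \ref{thm:area}).
\item If $N$ and the length of the molecule are at most $L$, then $\psi$ is within $\varepsilon$ in $H^1$ of a block-sparse MPS with $C(L/\varepsilon)^c$ explicit orbitals and ranks at most $\exp(C\log^{12}(L/\varepsilon))$ (Theorem \ref{thm:mps}).
\item For fixed $Z,b,\gamma$, a block-sparse MPS of this accuracy can be computed deterministically from the nuclear data in $\exp(O(\log^c(L/\varepsilon)))$ operations (Theorem \ref{thm:solver}).
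\end{enumerate}
We do not require neutrality, periodicity or weak correlation. The gap is a hypothesis, as in the lattice results. We do not obtain polynomial bounds, and the solver is meant to establish a complexity bound rather than for practical use.

The proof rests on three observations. First, a maximum principle for test charges shows that from the point of view of lower bounds on the energy, each electron is attracted only by nearby nuclei. This gives local bounds that are uniform in $N$. Second, since the particle number is conserved, the long-range repulsion can be written in terms of the numbers of electrons to the left of each position, which are the block indices of \cite{BGP}. In these variables it decays like $r^{-3}$, and the gap bounds their fluctuations, as is familiar from the theory of insulators \cite{SWM}. Third, a Taylor expansion in the couplings across the cuts yields low-rank spectral filters from form bounds, with operator norms entering only logarithmically. We combine this with the technique of Arad, Kitaev, Landau and Vazirani \cite{AKLV} of distributing a Chebyshev polynomial over many cuts, and with widely spaced cuts as in \cite{KS}. The solver uses the enumeration of boundary data from \cite{AAI,LVV} and a truncation estimate from \cite{LVV}.

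The paper is organized as follows. Section \ref{sec:prelim} fixes assumptions and notation. The local bounds are proved in Section \ref{sec:local}, and in Section \ref{sec:dec} we use them to decouple the Hamiltonian. Section \ref{sec:ranks} contains the rank bounds and Section \ref{sec:solver} the solver. Two technical proofs are given in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Chain molecules}
Let $\fh=L^2(\R^3;\C^2)$ and $\cH_N=\bigwedge^N\fh$. The usual factor $\frac12$ in the kinetic energy has been removed from \eqref{eq:H} by scaling. We write $x=(t,y)\in\R\times\R^2$ and assume the following throughout.

\begin{assumption}\label{ass}
All nuclei lie in $\{|y|\le b\}$, and each slab $\{s\le t\le s+1\}$ contains nuclear charge at most $Z$. The infimum $E$ of the spectrum of $H$ on $\cH_N$ is a simple eigenvalue with normalized eigenfunction $\psi$, and the remaining spectrum lies in $[E+\gamma,\infty)$, where $0<\gamma\le1$.
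\end{assumption}

We write $c$ for positive absolute constants and $C$ for constants of the form $(2+Z+b+1/\gamma)^c$. Both may change from line to line, and ``$\ell\ge C$'' means that $\ell$ exceeds a sufficiently large such constant. Operator inequalities are meant in the sense of forms.

For functions of the electron positions, $\EE$ and $\norm\cdot_p$ denote the expectation and the $L^p$-norm for the probability density $|\psi|^2$. For real, bounded Lipschitz functions $G$, not necessarily symmetric, integration by parts gives
\begin{equation}\label{eq:gsr}
 \ip{G\psi}{(H-E)G\psi}=\EE|\nabla G|^2 .
\end{equation}
For symmetric $G$, this implies $\gamma\operatorname{Var}G\le\EE|\nabla G|^2$. We also use the IMS formula $H=\sum_j\theta_jH\theta_j-\sum_j|\nabla\theta_j|^2$ for real Lipschitz functions with $\sum_j\theta_j^2=1$; see \cite[Sec.~3.1]{CFKS}.

\subsection{Second quantization and ranks}
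A plane $t=s$ splits $\fh$ into two orthogonal subspaces. The wedge product identifies the Fock space over $\fh$ with the tensor product of the two corresponding Fock spaces, so that
\[
 \cH_N=\bigoplus_{n=0}^N\cH^<_n\otimes\cH^>_{N-n}.
\]
The rank and the singular values $\sigma_j$ of a vector at $s$ refer to this tensor product. The entanglement entropy is $-\sum_j\sigma_j^2\log\sigma_j^2$. We always take singular value decompositions blockwise, so that singular vectors have definite particle numbers.

For an operator $X$ on $\cH_N$, we let $\rank_sX$ be the least $r$ such that $X$ is the restriction of a sum of $r$ tensor products of bounded operators. This rank is subadditive and submultiplicative. We call $X$ a \emph{left operator} at $s$ if $X=\bigoplus_nX_n\otimes I$, and define \emph{right operators} analogously. Left and right operators commute. Note that the number of electrons to the left of $s$ is both a left and a right operator.

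For $K$ ordered orthonormal orbitals, the MPS ranks of a vector are its ranks for the $K-1$ splittings into the first $k$ and the remaining orbitals. We use two facts. Every $N$-particle vector has a block-sparse MPS representation with these ranks \cite[Sec.~3]{BGP}. If a tensor has approximations of rank $r$ with error $\varepsilon$ at each of $k$ positions, then TT-SVD truncation gives one approximation with rank at most $r$ at all these positions and error at most $\sqrt k\,\varepsilon$ \cite{Os}; performed blockwise, it preserves the particle number \cite[Sec.~4]{BGP}.

\subsection{Local operators}
The \emph{cells} are the slabs $I_m=(m,m+1)\times\R^2$, $m\in\mathbb Z$. On each cell, let $D=-\Delta+|y|^2\ge2$ with Neumann boundary conditions. It has explicit eigenfunctions, and at most $M^c$ eigenvalues below $M\ge2$. For a union of cells $\cT$, let $P_\cT$ be the number of electrons in $\cT$, let $T_\cT$ be the form $\sum_i\norm{\one_\cT(x_i)\nabla_i\varphi}^2$, and set
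\[
 D_\cT=T_\cT+\sum_i|y_i|^2\one_\cT(x_i),\qquad n_m=\sum_i(1+|y_i|)^2\one_{I_m}(x_i).
\]
We write $\cT^r$ for the $r$-neighborhood of $\cT$.

Let $\chi_m(t)$ be $1$ for $t\le m$, $0$ for $t\ge m+1$, and affine in between. We define
\[
 S_m=\sum_i\chi_m(t_i),\qquad Q_m=S_m-\bar S_m,
\]
where $\bar S_m$ is the smallest median of $S_m$ with respect to $|\psi|^2$. The sequence $\bar S_m$ is nondecreasing, equal to $0$ for $m$ near $-\infty$ and to $N$ for $m$ near $+\infty$. Hence for each configuration, only finitely many $Q_m$ are nonzero.

\subsection{Folding}
Restriction to a half-space does not preserve $H^1(\R^3)$. We therefore use the folding construction of Coifman and Meyer \cite{CM}. Let a set of integers with mutual distances at least $2$ be given, which we call \emph{cuts}. The corresponding planes divide $\R^3$ into \emph{segments}, and the \emph{zone} of a cut $s$ is $\{|t-s|<1\}$. Fix a smooth $O\colon[0,1]\to\mathrm{SO}(2)$ that equals $2^{-1/2}\left(\begin{smallmatrix}1&1\\-1&1\end{smallmatrix}\right)$ near $0$ and the identity near $1$. Define a unitary $U$ on $\fh$ by
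\[
 \begin{pmatrix}Uu(s+\tau,y)\\Uu(s-\tau,y)\end{pmatrix}=O(\tau)\begin{pmatrix}u(s+\tau,y)\\u(s-\tau,y)\end{pmatrix},\qquad0<\tau<1,
\]
in each zone, and by $Uu=u$ elsewhere.

Near a cut, $U$ places the even part of $u$ on the right and the odd part on the left. It thus maps $H^1(\R^3)$ onto the form domain, and $H^2(\R^3)$ boundedly into the domain, of the segmentwise Laplacian with Neumann conditions at left ends and Dirichlet conditions at right ends. We write $U$ also for $U^{\otimes N}$ and set
\[
 \hp=U\psi,\qquad\hH=UHU^*.
\]
Gradients of folded functions are taken segmentwise. The singular values of $\hp$ at a cut do not depend on which other cuts are present, since folding at another cut is a unitary acting on one side.

\section{Uniform Local Bounds}\label{sec:local}

Inside a molecule of length $L$, the potential $V$ is typically of order $\log L$. The following lemma removes its long-range part. As in \cite{Lieb}, we treat some of the electrons as distinguishable.

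\begin{lemma}\label{lem:screen}
There is $R\le C$ such that, with $\cN$ the set of points within distance $R$ of a nucleus, we have on $\fh\otimes\cH_{N-1}$
\begin{equation}\label{eq:screen1}
 H-E\ge\frac\gamma2-C\one_\cN(x_1)+\frac12\#\{i\ge2:|x_i-x_1|\le1\},
\end{equation}
and on $\fh^{\otimes k}\otimes\cH_{N-k}$, for $0\le k\le N$,
\begin{equation}\label{eq:screenk}
 H-E\ge\sum_{i=1}^k\bigl(-\tfrac12\Delta_i-C\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix a real, radial, smooth function $g$ with $\norm g=1$ and compact support in the open unit ball. For $\varrho\geq1$, let
\[
 g_\varrho=\varrho^{-3/2}g(\cdot/\varrho),\qquad v_\varrho=g_\varrho^2*|\cdot|^{-1},\qquad V_\varrho=g_\varrho^2*V.
\]
By Newton's theorem, $v_\varrho(x)=\int g(z)^2/\max\{|x|,\varrho|z|\}\,dz$. Thus $v_\varrho$ is superharmonic, nonincreasing in $|x|$ and in $\varrho$, bounded by $\min\{1/|x|,c/\varrho\}$, and equal to $1/|x|$ for $|x|\ge\varrho$. Let $R\ge\varrho$. Since a ball of radius $R$ contains nuclear charge at most $3RZ$,
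\begin{equation}\label{eq:lapV}
 0\le-\Delta V_R\le cZR^{-2}.
\end{equation}
We replace $k$ electrons by smeared classical charges at $z=(z_1,\dots,z_k)$. On $\cH_{N-k}$, let
\[
 A_k(z)=H_{N-k}+\sum_{j=1}^k\Bigl(\sum_iv_\varrho(z_j-x_i)-V_R(z_j)\Bigr)+\sum_{j<j'}v_\varrho(z_j-z_{j'}).
\]
For $k\ge1$, let $e_k=\inf_z\inf\operatorname{spec}A_k(z)$, which is finite, and set $e_0=E+\gamma$. We claim that for suitable $\varrho,R\le C$,
\begin{equation}\label{eq:ek}
 e_k\ge e_{k-1}-\gamma/2 .
\end{equation}
Fix $z$, let $d=\min_i|x_i-z_k|$ (with $d=\infty$ if $k=N$), and let $\varphi\in\cH_{N-k}$ be a unit vector in $H^1$. We consider two cases.

If $\varphi$ is supported in $\{d\ge\varrho\}$, we replace the charge $z_k$ by an electron. For a unit spinor $\zeta\in\C^2$, let $\varphi^+=a^*(g_\varrho(\cdot-z_k)\zeta)\varphi$, where $a^*$ is the creation operator. The terms in the antisymmetrization have disjoint supports, so $\norm{\varphi^+}=1$ and there are no exchange terms. Using $V_\varrho\ge V_R$ and $g_\varrho^2*v_\varrho\le v_\varrho$, we obtain
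\[
 \ip{\varphi^+}{A_{k-1}(z_1,\dots,z_{k-1})\varphi^+}\le\ip\varphi{A_k(z)\varphi}+c\varrho^{-2}.
\]
The left side is at least $e_{k-1}$. For $k=1$, this holds because $\varphi^+$ is linear in $\zeta$, so that we can choose $\zeta$ with $\varphi^+\perp\psi$.

If $\varphi$ is supported in $\{d\le2\varrho\}$, we compare $A_k(z)$ with its average over the positions of the last charge on the sphere of radius $4\varrho$ about $z_k$. This average is at least $e_k$. By superharmonicity, averaging increases none of the terms $v_\varrho$. The term of the nearest electron drops from at least $1/(2\varrho)$ to at most $1/(4\varrho)$. By \eqref{eq:lapV}, the term $-V_R(z_k)$ increases by at most $cZ\varrho^2R^{-2}$, which is at most $1/(8\varrho)$ if $R^2\ge8cZ\varrho^3$. Then $\ip\varphi{A_k(z)\varphi}\ge e_k+1/(8\varrho)$.

The IMS formula with two functions of $d$ subordinate to these cases gives, after taking the infimum over $z$,
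\[
 e_k\ge\min\Bigl\{e_{k-1}-c\varrho^{-2},\ e_k+\frac1{8\varrho}\Bigr\}-c\varrho^{-2}.
\]
For $\varrho\ge C$, the minimum cannot be attained by the second entry, and \eqref{eq:ek} follows. In particular, $e_1\ge E+\gamma/2$ and $e_k\ge E-k$.

On $\fh^{\otimes k}\otimes\cH_{N-k}$, we now write
\[
 H=A_k(x_1,\dots,x_k)+\sum_{i\le k}\bigl(-\Delta_i-(V-V_R)(x_i)\bigr)+\sum_{i\le k,\ i'>i}\bigl(|\cdot|^{-1}-v_\varrho\bigr)(x_i-x_{i'}).
\]
The last pair potential is nonnegative, and it is at least $\frac12$ on the unit ball. Moreover, $V-V_R\le\sum_aZ_a|x-R_a|^{-1}\one_{\{|x-R_a|\le R\}}$. Hardy's inequality on a ball $B$ of radius $R\geq 1$ gives
\[
 \int_B\frac{|u|^2}{|x-R_a|}\le\int_B\bigl(\eta|\nabla u|^2+c\eta^{-1}|u|^2\bigr),\qquad0<\eta\le1.
\]
Since $\sum_aZ_a\one_{\{|x-R_a|\le R\}}\le3RZ\,\one_\cN$, we obtain $V-V_R\le-\frac12\Delta+C\one_\cN$. Both assertions follow.
\end{proof}

\begin{cor}\label{cor:kin}
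For every union of cells $\cT$ and every set of cuts, we have on $\cH_N$
\[
 T_\cT\le2(H-E)+CP_{\cT^1},\qquad D_\cT\le4(\hH-E)+C\sum_{I_m\subset\cT^3}n_m .
\]
\end{cor}

\begin{proof}
Let $\theta$ and $\bar\theta$ be the cosine and sine of $\frac\pi2\min\{1,\dist(x,\cT)\}$. We apply the IMS formula to $\theta_J=\prod_{i\in J}\theta(x_i)\prod_{i\notin J}\bar\theta(x_i)$ for $J\subseteq\{1,\dots,N\}$. The localization error is at most $cP_{\cT^1}$. For $\varphi\in\cH_N$, the function $\theta_J\varphi$ is antisymmetric in the variables outside $J$, so \eqref{eq:screenk} applies to it. Summation over $J$ gives
\[
 \ip\varphi{(H-E+cP_{\cT^1})\varphi}\ge\sum_i\Bigl(\tfrac12\norm{\nabla_i(\theta(x_i)\varphi)}^2-C\norm{\theta(x_i)\varphi}^2\Bigr),
\]
which implies the first bound. If $\cT$ splits no zone, then $P_\cT$ commutes with $U$ and $U^*T_\cT U\le2T_\cT+cP_\cT$. The second bound follows by completing zones before and after applying the first.
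\end{proof}

It is essential for what follows that the coefficient of $H-E$ does not depend on the size of $\cT$. We next bound particle numbers and their fluctuations.

\begin{lemma}\label{lem:mom}
For all $m\in\mathbb Z$ and $p\ge1$, we have $\norm{n_m}_p+\norm{Q_m}_p\le Cp^4$. If the nuclei lie in $\{0\le t\le L\}$ with $L\ge1$, then $\EE\max_i|t_i|\le CL^2$. The same bounds hold with respect to $|\hp|^2$ for every set of cuts.
\end{lemma}

\begin{proof}
Let $\kappa=\sqrt\gamma/2$, let $\omega>0$ be a Lipschitz function on $\R^3$ with $|\nabla\omega|\le\kappa\min\{\omega,1\}$, and let $F=\sum_i\omega(x_i)$. We first show
\begin{equation}\label{eq:Fmom}
 \norm F_p\le c(F_0+p^2),\qquad F_0=C\int_{\cN^1}\omega .
\end{equation}
By monotone convergence, we may assume that $\omega$ is bounded. Let $G=\exp\sqrt{1+F}$ and $G_i=\omega(x_i)^{1/2}G$. From $|\nabla F|^2\le\kappa^2F$ and $|\nabla\sqrt\omega|^2\le\kappa^2\omega/4$, we obtain $\sum_i|\nabla G_i|^2\le\kappa^2FG^2$. We apply \eqref{eq:gsr} and \eqref{eq:screen1} to $G_i\psi$, with the $i$-th electron distinguished, and sum over $i$:
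\[
 \EE\Bigl[G^2\Bigl(\frac\gamma4F+\sum_i\omega(x_i)\bigl(\tfrac12\#\{i'\ne i:|x_i-x_{i'}|\le1\}-C\one_\cN(x_i)\bigr)\Bigr)\Bigr]\le0 .
\]
Divide $\R^3$ into cubes of side $\frac12$. The electrons in a cube contribute a negative amount to the inner sum only if the cube meets $\cN$ and contains at most $2C+1$ of them. This amount is then bounded in modulus by $C$ times the integral of $\omega$ over the cube. Hence $\EE[G^2(F-F_0)]\le0$, and thus
\[
 \EE[G^2\one_{\{F\ge F_0+1\}}]\le\EE[G^2(F_0-F)_+]\le F_0e^{2\sqrt{1+F_0}}.
\]
It follows that $\EE G^2\le e^{4\sqrt{2+F_0}}$, and Markov's inequality gives \eqref{eq:Fmom}.

Let $h(u)=e^u$ for $u\le0$ and $h(u)=1+u$ for $u\ge0$. For $\omega=h(\frac\kappa2(|y|-|t-m|))$, we have $F_0\le C$ and $n_m\le CF^2$, which gives the bound for $n_m$. The choice $\omega=1+\kappa|t|$ gives the bound for $\max_i|t_i|$.

For $Q_m$, we use the Poincar\'e inequality as in \cite{AS}. Let $X$ be the positive or the negative part of $Q_m$. It vanishes with probability at least $\frac12$, and $|\nabla X|^2\le n_m$. Therefore
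\[
 \EE X^{2p}\le2\operatorname{Var}X^p\le2p^2\gamma^{-1}\EE[X^{2p-2}n_m],
\]
and H\"older's inequality gives $\norm X_{2p}^2\le2p^2\gamma^{-1}\norm{n_m}_p\le Cp^6$.

Finally, folding commutes with $n_m$ if $I_m$ is not in a zone, and with the sum of the two $n_m$ in each zone. At least one $m'\in\{m-1,m\}$ is not a cut. Then $P_{\{t<m'\}}$ commutes with $U$ and differs from $S_m$ by at most $n_{m-1}+n_m$. Also, folding changes each $t_i$ by at most $2$. All bounds thus carry over to $\hp$.
\end{proof}

\section{Decoupling of the Hamiltonian}\label{sec:dec}

In this section, we fold at $q\geq1$ cuts $s_j=s_1+2\ell(j-1)$, where $\ell\ge\max\{C,q^4\}$ is an integer. We denote the segments by $\cS_0,\dots,\cS_q$ from left to right, and introduce the disjoint \emph{windows} $\cJ_j=\{|t-s_j|<\ell\}$. Expectations now refer to $|\hp|^2$. Errors are controlled by
\[
 Y^0=\sum_m\beta_m(1+n_m)^5,\qquad Y=\sum_m\beta_mX_m,
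\]
where $\beta_m=\sum_{j=1}^q(1+|m-s_j|)^{-3/2}$ and $X_m=(1+n_m+|Q_m|)^5$. Note that $\sum_m\beta_m\le cq$.

The slowly decaying part of the repulsion is that of charges on a line. With the hat functions $\phi_m=\chi_m-\chi_{m-1}$, we set
\[
 f(u)=(1+u^2)^{-1/2},\qquad\tilde f(t,t')=\sum_{m,m'}f(m-m')\phi_m(t)\phi_{m'}(t').
\]
Apart from this interaction, the coupling of adjacent segments can be confined to finitely many orbitals. This is the content of the following lemma, which is proved in Appendix \ref{app:rem}.

\begin{lemma}\label{lem:rem}
There is an explicit decomposition
\begin{equation}\label{eq:dec0}
 \hH=\sum_{j=0}^qg_j+\sum_{i<i'}\tilde f(t_i,t_{i'})+\sum_{j=1}^qW_j^0+\cR^0
\end{equation}
with the following properties. The operator $g_j$ acts on the electrons in $\cS_j$, with one-particle part $-\Delta-V$ and a pair potential of modulus at most $1+|x-x'|^{-1}$. The operator $W_j^0$ is a self-adjoint sum of one- and two-particle operators, with coefficients bounded by $\ell^c$, in at most $\ell^c$ orthonormal orbitals, each supported in one cell of $\cJ_j$. Moreover,
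\[
 \pm\cR^0\le C\ell^{-1/2}(\hH-E+Y^0),\qquad\pm\sum_jW_j^0\le\tfrac18(\hH-E)+CY^0 .
\]
\end{lemma}

We treat the remaining interaction by means of particle number conservation.

\begin{prop}\label{prop:model}
Let $\delta=\ell^{-1/5}$. There is a self-adjoint operator $H'=E_0+\sum_{j=0}^qh_j+W$ on $\cH_N$, with $E_0\in\R$ and $W=\sum_{j=1}^qW_j$, such that the following hold.
\begin{enumerate}[\rm(a)]
\item The $h_j$ are nonnegative, self-adjoint and commute. At $s_i$, the operator $h_j$ is a right operator if $i\le j$ and a left operator if $i>j$.
\item The $W_j$ are self-adjoint. At $s_i$, the operator $W_j$ is a right operator if $i<j$ and a left operator if $i>j$. The quantities $\norm{W_j}$, $\rank_{s_j}W_j$ and $|E_0-E|$ are at most $\ell^c$.
\item With a multiplication operator $0\le Y'\le CY$ satisfying $\EE Y'\le\delta$,
\[
 \tfrac12(\hH-E)-\delta\le H'-E\le2(\hH-E)+Y'.
\]
\item For $z\in[-2,2]$, we have $H'-E+(z-1)W\ge-\mu$, where $\mu=Cq\log^{20}\ell$.
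\end{enumerate}
\end{prop}

\begin{proof}
We have $\sum_i\phi_m(t_i)=(\bar S_m-\bar S_{m-1})+(Q_m-Q_{m-1})$. Since the sequence $Q_m$ has finite support, summation by parts produces no boundary terms and gives
\begin{equation}\label{eq:sbp}
 \sum_{i<i'}\tilde f(t_i,t_{i'})=\text{const}+\sum_i\bar V(t_i)+\frac12\sum_{m,m'}f_2(m-m')Q_mQ_{m'},
\end{equation}
where $\bar V$ is a bounded function and
\[
 f_2(u)=2f(u)-f(u+1)-f(u-1),\qquad|f_2(u)|\le c(1+|u|)^{-3}.
\]
The size of $\bar V$ will play no role. If $I_m\subset\cS_j$, then $Q_m$ is determined by the positions of the electrons in $\cS_j$ and the number of electrons to the left of $\cS_j$. On $\cH_N$, it is thus a right operator at $s_i$ for $i\le j$ and a left operator for $i>j$. The part of the double sum with $I_m,I_{m'}\subset\cS_j$ is bounded by $cN^2$, as one sees by undoing the summation by parts.

For the terms that couple different segments, let $\tilde Q_m=\max\{-\ell,\min\{\ell,Q_m\}\}$ and
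\[
 W_j=W_j^0+\sum_{s_j-\ell\le m<s_j\le m'<s_j+\ell}f_2(m-m')\tilde Q_m\tilde Q_{m'}.
\]
These operators have the properties in (b). For $d\ge1$,
\[
 \sum_j\sum_{\substack{m<s_j\le m'\\m'-m\ge d}}|f_2(m-m')Q_mQ_{m'}|\le\frac c{\sqrt d}\sum_j\sum_{m<s_j\le m'}\frac{Q_m^2+Q_{m'}^2}{(m'-m)^{5/2}}\le\frac{cY}{\sqrt d}.
\]
With $d=1$, this bounds $\sum_j(W_j-W_j^0)$ by $cY$. With $d=\ell$, it bounds the coupling terms that do not appear in any $W_j$. Since $|Q_mQ_{m'}-\tilde Q_m\tilde Q_{m'}|\le(|Q_m|^3+|Q_{m'}|^3)/\ell$, the replacement of $Q_m$ by $\tilde Q_m$ causes an error of at most $cY/\ell$. Let $\cR$ be the sum of $\cR^0$ and these two errors. Then, with some $1\le C_1\le C$,
\begin{equation}\label{eq:RW}
 \pm\cR\le C\ell^{-1/2}(\hH-E+Y),\qquad\pm W\le\tfrac18(\hH-E)+C_1Y .
\end{equation}

We compensate for $Y$ by a penalty that has small expectation. By Lemma \ref{lem:mom}, $\norm{X_m}_p\le Cp^{20}$. For $p=\lceil2\log\ell\rceil$ and a suitable $\Lambda=C\log^{20}\ell$, we obtain
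\[
 \EE(X_m-\Lambda)_+\le\Lambda(\norm{X_m}_p/\Lambda)^p\le\Lambda e^{-p}\le1/\ell .
\]
Hence $Y_\Lambda=\sum_m\beta_m(X_m-\Lambda)_+$ satisfies $Y\le Y_\Lambda+cq\Lambda$ and $\EE Y_\Lambda\le cq/\ell$. We define
\[
 H'=\hH-\cR+4C_1Y_\Lambda
\]
on the intersection of the form domains of $\hH$ and $Y$. Since $\ell\ge\max\{C,q^4\}$, we have $C\ell^{-1/2}q\Lambda\le\delta$. Thus \eqref{eq:RW} gives (c) with $Y'=C\ell^{-1/2}Y+4C_1Y_\Lambda$. It also gives (d), because
\[
 H'-E+(z-1)W\ge\bigl(1-\tfrac18-\tfrac38\bigr)(\hH-E)-4C_1(Y-Y_\Lambda)\ge-Cq\Lambda .
\]

It remains to prove (a). By construction, $H'-W=\sum_jh_j^0$, where $h_j^0$ consists of $g_j$ and those terms of \eqref{eq:sbp} and of the penalty that belong to $\cS_j$; the constant is included in $h_0^0$. Let $P_j=P_{\{t<s_j\}}$, $P_0=0$ and $P_{q+1}=N$. For fixed values of all $P_i$, the term $h_j^0$ is a closed semibounded form on the $j$-th tensor factor that depends only on the values of $P_j$ and $P_{j+1}$. Let $d_0=0$, and for $j\ge1$ let $d_j(n)$ be the infimum of the spectrum of $h_0^0+\dots+h_{j-1}^0$ on $\{P_j=n\}$. Since infima of spectra add for operators on different factors,
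\[
 h_j=h_j^0+d_j(P_j)-d_{j+1}(P_{j+1})\ge0 .
\]
The corrections telescope, and (a) holds with $E_0=d_{q+1}(N)=\inf\operatorname{spec}(H'-W)$. By (c), $|E_0-E|\le\norm W+\delta$.
\end{proof}

\section{Ranks of the Ground State}\label{sec:ranks}

\subsection{A low-rank filter}
In the setting of Section \ref{sec:dec}, we now approximate the projection onto a vector close to $\hp$. Up to logarithms, the error in the following lemma decays like $e^{-k/\sqrt q}$, whereas for large $k$ the ranks grow only like $e^{k/q}$.

\begin{lemma}\label{lem:filter}
There is a unit vector $\psi'\in\cH_N$ with $\norm{\psi'-\hp}\le\ell^{-1/12}$ such that for every integer $k\ge1$, there is an operator $\Phi=\sum_{j=1}^q\Phi_j$ on $\cH_N$ with
\[
 \norm{\Phi-\psi'\ip{\psi'}\cdot}\le3\exp\Bigl(-\frac k{C\sqrt q\log^{10}\ell}\Bigr),\qquad\sum_j\rank_{s_j}\Phi_j\le(k\ell)^{c(q+k/q)}.
\]
\end{lemma}

\begin{proof}
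We first pass to a bounded operator. Let $\Pi_j=\one_{[0,M]}(h_j)$ and $\Pi=\Pi_0\cdots\Pi_q$. By Proposition \ref{prop:model}(b),(c),
\[
 \norm{(I-\Pi)\hp}^2\le M^{-1}\sum_j\ip\hp{h_j\hp}\le\ell^c/M.
\]
Applying $\Pi$ does not increase the quadratic form of $\sum_jh_j$, and $\norm{W+E_0-E}\le\ell^c$. If $M$ is a sufficiently large fixed power of $\ell$, the Rayleigh quotient of $\Pi\hp$ for $H'$ is therefore at most $E+3\delta$. On the other hand, $H'-E\ge\frac\gamma2(I-\hp\ip\hp\cdot)-\delta$. By the min-max principle, the compression of $H'$ to the range of $\Pi$ has a simple lowest eigenvalue $E'\in[E-\delta,E+3\delta]$ with gap at least $\gamma/4$. A normalized eigenvector $\psi'$ of suitable phase satisfies $\norm{\psi'-\hp}^2\le16\delta/\gamma\le\ell^{-1/6}$.

The operator $W_j$ commutes with $\Pi_i$ for $i\ne j-1,j$. Hence $W_j'=\Pi_{j-1}\Pi_jW_j\Pi_{j-1}\Pi_j$ agrees with $\Pi W_j\Pi$ on the range of $\Pi$, and it retains the properties in Proposition \ref{prop:model}(b). For $z\in\C^q$, let
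\[
 A(z)=E_0-E'+\sum_jh_j\Pi_j+\sum_jz_jW_j',\qquad B(z)=\Bigl(I-\frac{A(z)}{\mu n}\Bigr)^n,
\]
where $n\le\ell^c$ is an integer with $n\ge\norm{A(z)}^2$ whenever all $|z_j|\le2$. In the following norm estimates, we restrict to the invariant subspace given by the range of $\Pi$.

For $z=(\zeta,\dots,\zeta)$ with $|\zeta|\le2$, Proposition \ref{prop:model}(d) gives $\operatorname{Re}A(z)\ge-2\mu$. Thus $\norm{I-A(z)/(\mu n)}^2\le1+5/n$ and $\norm{B(z)}\le e^{5/2}$. For $\zeta=1$, the operator $B(z)$ is self-adjoint, fixes $\psi'$, and has its remaining spectrum in $[0,1-a]$, where $a=\gamma/(8\mu)\le\frac18$. With the Chebyshev polynomial $\mathsf T_k$, let
\[
 p(u)=\mathsf T_k\Bigl(\frac{2u}{1-a}-1\Bigr)\Big/\mathsf T_k\Bigl(\frac{1+a}{1-a}\Bigr).
\]
Then $p(1)=1$ and $|p|\le2e^{-2k\sqrt a}$ on $[0,1-a]$. The three-term recurrence gives $\norm{\mathsf T_k(X)}\le(2\norm X+1)^k$ for any operator $X$, and hence $\norm{p(B(z))}\le2^{6k}$ for $|\zeta|\le2$. We expand in the variables $z_1,\dots,z_q$ and truncate:
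\[
 p(B(z))\Pi=\sum_\alpha z^\alpha\Phi^{(\alpha)},\qquad\Phi=\sum_{|\alpha|\le8k}\Phi^{(\alpha)}.
\]
By Cauchy's estimate in $\zeta$, the operator $\Phi$ differs from $p(B(1,\dots,1))\Pi$ by at most $2^{6k}2^{-8k}$. This proves the error bound.

For the ranks, we argue as in \cite{AKLV}. There are at most $(8k+1)^q$ indices $\alpha$ in the sum. For each, choose $j$ with $\alpha_j\le8k/q$ and assign $\Phi^{(\alpha)}$ to $\Phi_j$. By interpolation, $\Phi^{(\alpha)}$ is a linear combination of $(kn+1)^{q-1}$ operators, each the coefficient of $z_j^{\alpha_j}$ in $p(B(z))\Pi$ for fixed values of the other variables. For such values, $A(z)=A_<+A_>+z_jW_j'$ with a left operator $A_<$ and a right operator $A_>$ at $s_j$. Since these commute, the coefficient is a linear combination of the at most $(kn+1)^{2\alpha_j+2}$ words
\[
 A_<^{a_0}A_>^{b_0}\,W_j'\,A_<^{a_1}A_>^{b_1}\cdots W_j'\,A_<^{a_{\alpha_j}}A_>^{b_{\alpha_j}}\,\Pi ,\qquad0\le a_i,b_i\le kn.
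\]
Each has rank at most $\ell^{c\alpha_j}$ at $s_j$. Multiplying these counts completes the proof.
\end{proof}

\subsection{The area law}
We can now prove our first main result.

\begin{theorem}\label{thm:area}
Let Assumption \ref{ass} hold. For every $s\in\R$ and $\varepsilon\in(0,1)$, there is $\varphi\in\cH_N$ with
\[
 \norm{\psi-\varphi}\le\varepsilon,\qquad\rank_s\varphi\le\exp\bigl(C\log^{12}(e/\varepsilon)\bigr),
\]
and the entanglement entropy of $\psi$ at $s$ is at most $C$. Here $C=(2+Z+b+1/\gamma)^c$ with an absolute constant $c$. The same holds for every folded state $\hp$ at each of its cuts.
\end{theorem}

\begin{proof}
We begin with an approximation of fixed accuracy at a cut $s=s_1$. Let $q\ge C$ and $\ell=q^4$. On Fock space, let $\Gamma$ be the orthogonal projection onto the states in which $|P_{\{t<s\}}-\bar S_s|\le\ell$ and in which, in the cells between $s_1$ and $s_q$, only eigenfunctions of $D$ with eigenvalue at most $\ell^3$ are occupied. Then $\Gamma$ is a tensor product over the segments, and the part between $s_1$ and $s_q$ has a range of dimension $d\le\exp(\ell^c)$. By Corollary \ref{cor:kin} and Lemma \ref{lem:mom},
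\[
 \norm{(I-\Gamma)\hp}^2\le C/\ell+Cq\ell/\ell^3.
\]
With $\psi'$ from Lemma \ref{lem:filter}, the vector $\chi=\Gamma\psi'$ thus satisfies $\norm{\chi-\hp}\le\frac1{10}$.

Let $\Phi'=\Gamma\Phi\Gamma$, extended by zero from $\cH_N$ to Fock space. It differs from $\chi\ip\chi\cdot$ by at most the error bound $\eta$ of Lemma \ref{lem:filter}. After multiplication by $\Gamma$ on both sides, a tensor product of operators at $s_j$ is a sum of at most $d^2$ tensor products at $s$. The product of $\Gamma$ and the projection onto $\cH_N$ is a sum of at most $2\ell+1$ tensor products at $s$. Hence on the whole Fock space,
\[
 \Phi'=\sum_{i=1}^rA_i\otimes B_i,\qquad r\le(2\ell+1)\,d^2(k\ell)^{c(q+k/q)}.
\]
Let $k$ be a fixed power of $\ell$ with $k\ge q^2+q\log d$. Then $\log r\le c(k/q)\log q$. We can therefore fix $q\le C$ so large that $\eta$ and $r\eta$ are at most $\frac1{100}$, and then $r\le e^C$.

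Let $\sigma$ be the largest singular value of $\chi$ at $s$. Matrix elements of $\Phi'$ between unit vectors of rank one are bounded by $\sigma^2+\eta$. By Auerbach's lemma, we may take the $A_i$ to be a basis of their span such that both the $A_i$ and the dual functionals $A_i'$ have norm one. For unit vectors $v,v'$, the operator $\sum_i\ip v{B_iv'}A_i$ has norm at most $\sigma^2+\eta$. Applying $A_i'$ to it gives $\norm{B_i}\le\sigma^2+\eta$. Consequently,
\[
 0.81-\eta\le\norm{\Phi'}\le r(\sigma^2+\eta),
\]
and so $\sigma^2\ge1/(2r)$. Let $\varphi_0$ be a unit vector of rank one with $\ip\chi{\varphi_0}=\sigma$. Then $\varphi_1=\sigma^{-1}\Phi'\varphi_0\in\cH_N$ satisfies
\begin{equation}\label{eq:coarse}
 \norm{\varphi_1-\hp}\le\tfrac1{10}+\eta/\sigma\le\tfrac18,\qquad\rank_s\varphi_1\le e^C .
\end{equation}
After undoing the folding at $s_2,\dots,s_q$, we have \eqref{eq:coarse} for the single cut $s$.

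To improve the accuracy, let $\lambda=\log(e/\varepsilon)$. We apply Lemma \ref{lem:filter} again, with $q=1$, $\ell=\lceil C\varepsilon^{-12}\rceil$ and $k=\lceil C\lambda^{11}\rceil$, chosen such that $\norm{\psi'-\hp}\le\varepsilon/4$ and the error of $\Phi$ is at most $\varepsilon/4$. Then $|\ip{\psi'}{\varphi_1}|\ge\frac12$. The vector $\Phi\varphi_1/\ip{\psi'}{\varphi_1}$ is within $\varepsilon$ of $\hp$ and has rank at most $\exp(C\lambda^{12})$. This proves the rank bound for folded states.

For $\psi$ itself, we may assume $s=-1$ by translation, and we fold at $0$. Let $\Gamma$ now be the projection that admits in the cell $I_{-1}$ at most $C\lambda^4$ electrons, in eigenfunctions of $D$ with eigenvalue at most $C\varepsilon^{-2}$. By Corollary \ref{cor:kin} and Lemma \ref{lem:mom}, $\norm{(I-\Gamma)\hp}\le\varepsilon/2$. The admitted space on this cell has dimension at most $\exp(C\lambda^5)$. If $\varphi$ is the above approximation of $\hp$ at $0$ with error $\varepsilon/2$, then $\Gamma\varphi$ has rank at most $\exp(C\lambda^{12})$ at $-1$. Since $U$ acts to the right of $-1$, the vector $U^*\Gamma\varphi$ has the required properties.

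Finally, let $r_0=0$, and let $r_k$ be the integer part of the rank bound for $\varepsilon=2^{-k}$. The squared singular values with indices in $(r_k,r_{k+1}]$ have a sum $p_k\le4^{-k}$. The entropy is thus at most $\sum_kp_k\log(r_{k+1}/p_k)\le C$.
\end{proof}

\subsection{Approximation by block-sparse matrix product states}\label{ssc:mps}
From now on, let $L\ge3$, let $N\le L$, and let the nuclei lie in $\{0\le t\le L\}$. For $\varepsilon\in(0,1)$, we write $\lambda=\log(L/\varepsilon)$.

We fold at all even integers. Let parameters $M$, $\Lambda_0$ and an even integer $T$ be given. For each even $s$ with $-T\le s<T$, consider the Laplacian on the box $(s,s+2)\times(-\Lambda_0-1,\Lambda_0+1)^2$, with Neumann conditions at $t=s$ and Dirichlet conditions elsewhere. Our orbitals are its trigonometric eigenfunctions with eigenvalue at most $M$, with both spins, ordered by $s$. Their images under $U^*$ are orthonormal functions in $H^1(\R^3;\C^2)$. Let $\cF_s$ be the span of the Slater determinants of at most $\Lambda_0$ orbitals from the box $s$, and let $\Gamma_s$ be the orthogonal projection onto $\cF_s$. Let $\cV$ be the $N$-particle subspace of $\bigotimes_s\cF_s$.

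\begin{theorem}\label{thm:mps}
Let Assumption \ref{ass} hold. For suitable $M,T\le C(L/\varepsilon)^c$ and $\Lambda_0\le C\lambda^4$, depending only on $Z,b,\gamma,L,\varepsilon$, the number of orbitals is $K\le C(L/\varepsilon)^c$, and there is a block-sparse MPS $v\in\cV$ with all ranks at most $\exp(C\lambda^{12})$ such that
\[
 \norm{\psi-U^*v}_{H^1(\R^{3N})}\le\varepsilon .
\]
\end{theorem}

\begin{proof}
By Hardy's inequality, the total potential in \eqref{eq:H} maps $H^1$ to $L^2$ with norm at most $CL^c$. Hence $|E|$ and $\norm\psi_{H^2}$ are at most $CL^c$. Let $\theta\colon\R^3\to[0,1]$ be smooth, with first and second derivatives bounded by $c$, and independent of $t$ near the cuts. We choose it equal to $1$ on $[-T+2,T-2]\times[-\Lambda_0,\Lambda_0]^2$ and compactly supported in $(-T,T)\times(-\Lambda_0-1,\Lambda_0+1)^2$. Set
\begin{equation}\label{eq:xi}
 \xi=\Gamma\Theta\hp\in\cV,\qquad\Theta=\prod_i\theta(x_i),\quad\Gamma=\bigotimes_s\Gamma_s .
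\end{equation}
Both $\hp$ and $\Theta\hp$ lie in the domain of the segmentwise Laplacian, with graph norms at most $CL^c$. The function $\Theta\hp$ also lies in the domain of the Laplacian on the boxes, which commutes with $\Gamma$.

Let $\eta\in(0,1)$. By Lemma \ref{lem:mom}, the probability that some $|t_i|>T-2$, or that $n_m>\Lambda_0/2$ for some $|m|\le T$, is at most
\[
 CL^2/T+cT\exp\bigl(-(\Lambda_0/C)^{1/4}\bigr).
\]
The restriction of $\Theta\hp$ to orbitals with eigenvalue at most $M$ causes an error of at most $CL^c/M$. Thus $\norm{\hp-\Theta\hp}\le\eta$ and $\norm{\Theta\hp-\xi}\le\eta$ for suitable $M,T\le C(L/\eta)^c$ and $\Lambda_0\le C\log^4(L/\eta)$. Applying $\norm{\nabla\varphi}^2\le\norm{\Delta\varphi}\norm\varphi$ to both differences and unfolding, we obtain
\begin{equation}\label{eq:xierr}
 \norm{\psi-U^*\xi}_{H^1}\le CL^c\sqrt\eta .
\end{equation}
This is at most $\varepsilon/2$ for a suitable $\eta=(\varepsilon/L)^c/C$.

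The operator $\Gamma\Theta$ is a tensor product of contractions over the segments. Hence the rank bound of Theorem \ref{thm:area} holds for $\xi$ at every cut and for every accuracy. On $\cV$, we have $\norm{U^*\varphi}_{H^1}\le c\sqrt{NM}\norm\varphi$. TT-SVD truncation at the cuts therefore gives $v\in\cV$ with $\norm{U^*(\xi-v)}_{H^1}\le\varepsilon/2$ and ranks at most $\exp(C\lambda^{12})$ at the cuts. The ranks between orbitals of the same box are larger at most by the factor $\dim\cF_s\le\exp(C\lambda^5)$.
\end{proof}

\section{An Eigensolver of Quasi-Polynomial Complexity}\label{sec:solver}

We count arithmetic operations in exact arithmetic. As is customary, an SVD has cubic cost, and a one- or two-electron integral of explicitly given functions counts as one operation. We write $C_*$ for constants that depend only on $Z,b,\gamma$, not necessarily polynomially. A quantity is called \emph{polynomial} if it is at most $C_*(L/\varepsilon)^c$, and \emph{quasi-polynomial} if it is at most $\exp(C_*\lambda^c)$.

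\subsection{Gradient descent with truncation}
Let $\trunc_r$ denote successive blockwise SVD truncation to rank $r$ at each position of a tensor. Each of these truncations can be realized by a projection on either side, and so it increases neither the norm nor the other ranks. For a Hermitian operator $G$, we consider the following variant of the gradient scheme in \cite[Sec.~6]{BGP}:
\begin{equation}\label{eq:iter}
 v_{k+1}=\trunc_r(v_k-\alpha Gv_k).
\end{equation}
The truncation errors need not be small in norm. It suffices that they are almost orthogonal to one vector of low energy.

\begin{lemma}\label{lem:descent}
Let $0\le G\le1/\alpha$ on the $N$-particle subspace of a tensor product with at most $J$ positions. Let $\norm\xi\le1$ and $\ip\xi{G\xi}\le\delta$, and suppose that at each position, $\xi$ is within $\eta$ of a vector of rank $r_0$. Let
\[
 n=\lceil1/(16\alpha\delta)\rceil,\qquad nJ\bigl(\eta+\sqrt{r_0/r}\bigr)\le\tfrac14 .
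\]
If $\norm{v_0}\le1$ and $|\ip\xi{v_0}|\ge\frac34$, then one of $v_0,\dots,v_{n-1}$ has Rayleigh quotient at most $256\,\delta$.
\end{lemma}

\begin{proof}
With $e_k=\ip{v_k}{Gv_k}$, we have $\norm{v_{k+1}}^2\le\norm{v_k}^2-\alpha e_k$, and hence $\sum_k\alpha e_k\le1$. The part discarded in a single truncation has Euclidean norm at most $1$ and spectral norm at most $r^{-1/2}$. The best approximation of $\xi$ of rank $r_0$ has nuclear norm at most $\sqrt{r_0}$. As observed in \cite{LVV}, the inner product with $\xi$ therefore changes by at most $\eta+\sqrt{r_0/r}$. The first $n-1$ gradient steps change it by at most
\[
 \sum_{k<n-1}\alpha\sqrt{\delta e_k}\le\sqrt{\alpha\delta(n-1)}\le\tfrac14 .
\]
Thus $\norm{v_k}\ge\frac14$ for all $k<n$. For one of these $k$, we have $e_k\le1/(\alpha n)\le16\delta$.
\end{proof}

\subsection{Boundary Hamiltonians}
We produce starting values by a sweep from left to right, in which the unknown right part of the molecule is replaced by a space of bounded dimension. Let $\delta=10^{-8}\gamma$. We use the space $\cV$ and the vector $\xi$ from \eqref{eq:xi}, where the error in \eqref{eq:xierr} is made smaller than $(\varepsilon/L)^c/C_*$ with sufficiently large constants.

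For even $s\in[-T,T]$, let $\cF_{<s}$ and $\cF_{>s}$ be the tensor products of the spaces $\cF_{s'}$ to the left and to the right of the plane $t=s$. A \emph{boundary space} is a space $\C^r$ in which each unit vector is assigned a particle number in $\{0,\dots,N\}$. A \emph{boundary Hamiltonian} at $s$ is a Hermitian operator on the $N$-particle subspace of $\cF_{<s}\otimes\C^r$. Identity factors are omitted from the notation.

\begin{lemma}\label{lem:list}
For each $s$, one can generate at quasi-polynomial cost a list of boundary Hamiltonians with $r\le C_*$ and with polynomial norms and matrix product operator ranks, such that the following holds. For some $G_s$ in the list, there is a particle number-preserving isometry $J_s\colon\C^r\to\cF_{>s}$ such that $\xi_s=J_s^*\xi$ satisfies
\begin{equation}\label{eq:adm}
 \norm{J_s\xi_s-\xi}\le\delta,\qquad\ip{\xi_s}{G_s\xi_s}\le\delta,\qquad G_s\ge\tfrac12J_s^*(\hH-E)J_s .
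\end{equation}
\end{lemma}

The proof is given in Appendix \ref{app:list}. The list is short because the ranks in Theorem \ref{thm:area} are independent of $N$. The solver does not need to know which entry is $G_s$.

\subsection{The algorithm}
Let $\cE_s$ be the Fock space over the eigenfunctions of $D$ on $I_s$ and $I_{s+1}$ with eigenvalue at most $C$, and let $\Pi_s$ be the orthogonal projection onto it. By Corollary \ref{cor:kin} and Lemma \ref{lem:mom}, we can choose the constant such that $\norm{(I-\Pi_s)\hp}\le\frac1{100}$. Note that $\dim\cE_s\le C_*$. The solver stores at most one unit vector for each boundary Hamiltonian, and proceeds as follows.

\begin{enumerate}[1.]
\item For each $G$ in the list at $s=-T$, which is a matrix of bounded size, store a lowest eigenvector.
\item For $s=-T,-T+2,\dots,T-2$ and each $G$ in the list at $s+2$, do the following. For each $v$ stored at $s$, let $X$ run through a $\frac1{10}$-net of the particle number-preserving contractions from the boundary space of $v$ to the tensor product of $\cE_s$ and the boundary space of $G$. Run \eqref{eq:iter} from each $v_0=\Gamma_sXv$. Among all nonzero iterates, normalize and store one with the smallest Rayleigh quotient for $G$.
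\item Let $\delta_0=\varepsilon^2/(C_*L)$. For each $v_0\in\cV$ stored at $s=T$, and each $E'$ in a grid of mesh $\delta_0$ in $[-CL^c,CL^c]$, run \eqref{eq:iter} with $G$ the compression of $\hH-E'$ to $\cV$. Return a normalized iterate with the smallest Rayleigh quotient for $\hH$.
\end{enumerate}

The truncations are performed at the cuts. The step size $\alpha$ is the reciprocal of a polynomial bound for $\norm G$. The numbers $n$ and $r$ are chosen as in Lemma \ref{lem:descent}, with tolerance $\delta$ in step 2 and $2\delta_0$ in step 3, with $\eta=1/(8nJ)$, and with $r_0$ the rank bound of Theorem \ref{thm:area} for the error $\eta$.

\begin{theorem}\label{thm:solver}
Let Assumption \ref{ass} hold. Given the nuclei and $N,Z,b,\gamma,L,\varepsilon$, the above algorithm uses at most $\exp(C_*\log^c(L/\varepsilon))$ operations. It returns a normalized block-sparse MPS $v\in\cV$ such that, for a suitable phase of $\psi$,
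\[
 \norm{\psi-U^*v}_{H^1(\R^{3N})}\le\varepsilon,\qquad0\le\ip v{\hH v}-E\le\varepsilon^2 .
\]
\end{theorem}

\begin{proof}
The numbers of cuts, grid points and steps are polynomial, and the nets have at most $C_*$ elements. The lengths of the lists, the dimensions of the $\cF_s$ and the truncation rank are quasi-polynomial. Each step of \eqref{eq:iter}, as well as the final splitting of the cores into single orbitals, has a cost bounded by a fixed power of these quantities. This proves the bound on the number of operations.

We show by induction that the vector $v$ stored for $G_s$ satisfies $\ip v{G_sv}\le256\delta$. For $s=-T$, this follows from \eqref{eq:adm}. Suppose that it holds at $s$. By \eqref{eq:adm} and the gap,
\begin{equation}\label{eq:overlap}
 |\ip\hp{J_sv}|^2\ge1-512\delta/\gamma\ge1-10^{-5}.
\end{equation}
For the contraction $X=(\Pi_s\otimes J_{s+2}^*)J_s$, we have
\[
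 \ip{\xi_{s+2}}{\Gamma_sXv}=\ip{\Pi_sJ_{s+2}\xi_{s+2}}{J_sv},\qquad\norm{\Pi_sJ_{s+2}\xi_{s+2}-\hp}\le\tfrac1{50}.
\]
Hence one of the starting values for $G_{s+2}$ satisfies $\norm{v_0}\le1$ and $|\ip{\xi_{s+2}}{v_0}|\ge\frac34$. The vector $\xi_{s+2}$ inherits the rank bounds of $\xi$, and Lemma \ref{lem:descent} gives the assertion at $s+2$.

Since $\cF_{>T}=\C$, the vector stored for $G_T$ lies in $\cV$. By \eqref{eq:overlap}, its overlap with $\xi$ is at least $\frac34$. One grid point satisfies $E-\delta_0\le E'\le E$. For this point, $G\ge0$, and $\ip\xi{G\xi}\le2\delta_0$ by \eqref{eq:xierr}. Lemma \ref{lem:descent} shows that the output satisfies $\ip v{(\hH-E)v}\le512\delta_0$. Therefore $\norm{U^*v-\psi}^2\le1024\delta_0/\gamma$ for a suitable phase. Corollary \ref{cor:kin} with $\cT=\R^3$ gives $\norm{\nabla(U^*v-\psi)}^2\le CN\delta_0$, and the claim follows from the choice of $\delta_0$.
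\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:rem}}\label{app:rem}

\begin{proof}
For a function $v$ of one or two electrons, we write $\norm v_D=\norm{D^{1/2}v}$ or $\norm v_D=\norm{(D_1+D_2)^{1/2}v}$, respectively. This norm dominates the cellwise $H^1$-norm, and $U^*$ is bounded with respect to it. By reflection, Hardy's inequality holds on each cell in the form $\norm{|\cdot-z|^{-1}v}_{L^2(I_m)}\le c\norm v_{H^1(I_m)}$ for all $z\in\R^3$.

We begin with the one-particle terms. In the coordinates $(\tau,y)$ of a zone, $V$ acts as a diagonal matrix with entries $V_\pm=V(s_j\pm\tau,y)$. The matrix $A=O\,\partial_\tau O^{\mathsf T}$ is skew-symmetric and compactly supported in $0<\tau<1$. Expanding $\norm{\partial_\tau v+Av}^2$, we obtain the identity of forms
\[
 U(-\Delta-V)U^*=-\Delta-V+\sum_ju_j,\qquad u_j=-2A\partial_\tau-A'-A^2+V-OVO^{\mathsf T},
\]
with the segmentwise Laplacian on the right. The operator $u_j$ acts on the $j$-th zone and is symmetric on the form domain of $D$. The matrix $V-OVO^{\mathsf T}$ has norm at most $|V_+-V_-|$. A nucleus at distance $d\ge2$ from the plane $t=s_j$ contributes at most $cZ_ad^{-2}$ to this difference, and the remaining nuclei are covered by Hardy's inequality. Thus $\norm{u_jv}\le C\norm v_D$.

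For the two-particle terms, let
\[
 w=(U\otimes U)\,|x-x'|^{-1}\,(U\otimes U)^*-\tilde f(t,t').
\]
By a \emph{piece} we mean a zone, or a cell that is not contained in a zone. The operator $w$ commutes with functions of $y,y'$ and with the indicator function of each product of two pieces. On each such product, $\norm{wv}\le c\norm v_D$. If the two pieces have distance $d\ge1$, then
\begin{equation}\label{eq:wdecay}
 \pm w\le c(1+|y|)^2(1+|y'|)^2\cdot\begin{cases}d^{-3}&\text{if neither piece is a zone,}\\d^{-2}&\text{otherwise.}\end{cases}
\end{equation}
Indeed, $|x-x'|^{-1}$ differs from $|t-t'|^{-1}$ by at most $|y-y'|^2d^{-3}$, and the bilinear interpolant $\tilde f$ differs from it by at most $cd^{-3}$. This gives the first case. In the second, we compare both with the constant $1/d$, which commutes with $U\otimes U$.

We call a pair of pieces \emph{crossing} if one of them is a zone or if a cut lies between them. On the other pairs, $w$ is a multiplication operator within a single segment, and we take it as the pair potential in $g_j$. For $d_0\ge1$, the sum over all electron pairs of the terms $w$ on any set of crossing pairs of distance at least $d_0$ lies between $\pm cd_0^{-1/2}Y^0$. To see this, we use \eqref{eq:wdecay}, extract the factor $d_0^{-1/2}$, and estimate $n_mn_{m'}\le n_m^2+n_{m'}^2$. For cells on opposite sides of $s_j$, summing $d^{-5/2}$ over $m'$ gives at most $c(1+|m-s_j|)^{-3/2}$. For pairs that contain the $j$-th zone, the factor $d^{-3/2}$ is summable, and it is bounded by $c(1+|m-s_j|)^{-3/2}$ for the cells $I_m$ of the other piece.

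Let $w_j$ be the restriction of $w$ to the crossing pairs in $\cJ_j\times\cJ_j$. All remaining crossing pairs have distance at least $\ell-1$. We include them in $\cR^0$, to which they contribute at most $c\ell^{-1/2}Y^0$. Let $\tilde W_j$ be the sum of $u_j$ over all electrons and of $w_j$ over all electron pairs.

In $\sum_j\tilde W_j$, the pairs of pieces of distance at least $1$ contribute at most $cY^0$. All other terms act in the sets $\cT_j=\{|t-s_j|<2\}$. They commute with the decomposition according to which electrons lie in $\cT_j$, and so does $D_{\cT_j}$. If there are $n\geq1$ such electrons, we estimate each of the at most $n^2$ terms by
\[
 C\norm v\norm v_D\le\frac1{64n}\norm v_D^2+Cn\norm v^2 .
\]
Each electron occurs in $n$ terms, so the total is at most $\frac1{64}D_{\cT_j}+CP_{\cT_j}^3$. Corollary \ref{cor:kin}, applied to $\bigcup_j\cT_j$, gives
\begin{equation}\label{eq:tildeW}
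 \pm\sum_j\tilde W_j\le\tfrac1{16}(\hH-E)+CY^0 .
\end{equation}

Finally, let $M=\ell^{13}$, and let $\pi_j$ be the spectral projection of $D$ onto $[0,M^2]$ on the cells of $\cJ_j$. We obtain $W_j^0$ from $\tilde W_j$ by replacing $u_j$ by $\pi_ju_j\pi_j$ and $w_j$ by $(\pi_j\otimes\pi_j)w_j(\pi_j\otimes\pi_j)$. This operator has the asserted structure. Let $(a,\pi)$ stand for $(u_j,\pi_j)$ or $(w_j,\pi_j\otimes\pi_j)$. For $v$ supported in the window, $\norm{\pi v}_D\le\norm v_D$ and $\norm{v-\pi v}\le\min\{\norm v,\norm v_D/M\}$. By the symmetry of $a$ and Young's inequality, for every $n\ge1$,
\begin{align*}
 |\ip v{av}-\ip{\pi v}{a\pi v}|&=|\ip{v-\pi v}{av}+\ip{a\pi v}{v-\pi v}|\\
 &\le CM^{-1/2}\norm v_D^{3/2}\norm v^{1/2}\le CM^{-1/2}\bigl(n^{-1}\norm v_D^2+n^3\norm v^2\bigr).
\end{align*}
Summing as before, with $n$ the number of electrons in $\cJ_j$, we obtain
\[
 \pm\sum_j(\tilde W_j-W_j^0)\le CM^{-1/2}\sum_j\bigl(D_{\cJ_j}+P_{\cJ_j}^5\bigr)\le CM^{-1/2}\ell^6(\hH-E+Y^0).
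\]
Here we have used Corollary \ref{cor:kin}, the bound $P_{\cJ_j}^5\le(2\ell)^4\sum_{I_m\subset\cJ_j}n_m^5$, and $\beta_m\ge(2\ell)^{-3/2}$ for $I_m\subset\cJ_j^3$. We include this difference in $\cR^0$. Since $M^{-1/2}\ell^6=\ell^{-1/2}$ and $\ell\ge C$, both asserted inequalities now follow, the second with \eqref{eq:tildeW}.
\end{proof}

\section{Proof of Lemma \ref{lem:list}}\label{app:list}

\begin{proof}
We undo the folding at all cuts other than $s$. This changes the orbitals by a unitary on each side of $s$, and we keep the notation for the transformed spaces and vectors. Undoing a folding moves electrons only between adjacent cells, so all elements of $\cV$ are supported where $n_m\le c\Lambda_0^3$ for every $m$. On this set,
\begin{equation}\label{eq:Ysup}
 Y^0\le C_*\lambda^c,\qquad Y\le c(L\Lambda_0)^{15}.
\end{equation}
Let $\delta'=\delta/10$.

We first construct $J_s$. We apply Proposition \ref{prop:model} with $q=1$, $s_1=s$ and $\ell\le C$ so large that $\delta_1=\ell^{-1/5}\le\delta'/10$. By \eqref{eq:Ysup},
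\[
 \norm{(Y')^{1/2}\xi}\le\sqrt{\delta_1}+C(L\Lambda_0)^8\norm{\xi-\hp}.
\]
Since $\Lambda_0$ depends only polylogarithmically on the accuracy in \eqref{eq:xierr}, our choice of this accuracy and part (c) of the proposition give $\ip\xi{(H'-E)\xi}\le3\delta_1$.

Let $\xi'$ be a blockwise SVD truncation of $\xi$ at $s$ to rank $r$. Let $J_s$ map the unit vectors of $\C^r$ to the retained right singular vectors, so that $\xi'=J_sJ_s^*\xi$. The vector $\xi'$ is the image of $\xi$ under an orthogonal projection that is a right operator, and hence $\ip{\xi'}{h_0\xi'}\le\ip\xi{h_0\xi}$. It is also the image under an orthogonal projection that is a left operator, and hence $\ip{\xi'}{h_1\xi'}\le\ip\xi{h_1\xi}$. Therefore
\[
 \ip{\xi'}{(H'-E)\xi'}\le3\delta_1+2\norm{W+E_0-E}\,\norm{\xi-\xi'}.
\]
By Theorem \ref{thm:area}, some $r\le C_*$ makes the right side at most $4\delta_1$ and gives $\norm{\xi-\xi'}\le\delta$. Using part (c) once more, we obtain
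\begin{equation}\label{eq:lowen}
 \ip{\xi'}{(\hH-E)\xi'}\le10\delta_1\le\delta' .
\end{equation}

Next we show that $J_s^*(\hH-E)J_s$ is approximately determined by few parameters. We apply Lemma \ref{lem:rem} with $q=1$ and a new value $\ell\le C_*\lambda^c$. By \eqref{eq:Ysup}, we can choose it such that $\pm\cR^0\le\delta'(\hH-E+1)$ on $\cV$. By \eqref{eq:dec0},
\[
 \hH-E-\cR^0=H_<+H_>+W_1^0+\sum_{m\le s\le m'}f(m'-m)\,\nu_m^<\otimes\nu_{m'}^>.
\]
Here $H_<$ and $H_>$ are explicit operators on the two sides, and $\nu_m^<$ and $\nu_m^>$ are the sums of $\phi_m(t_i)$ over the electrons with $t_i<s$ and $t_i>s$, respectively. The operator $W_1^0$ is an explicit sum of at most $\ell^c$ tensor products.

On $\cV$, only $|m|,|m'|\le T$ contribute to the last sum, and changing each value of $f$ by at most $\delta'/N^2$ changes this sum by at most $\delta'$. For $2^a\le s-m<2^{a+1}$ with $a\geq 0$, we expand $f$ about $u_0=m'-s+\frac32\,2^a$. On the disc of radius $2^a$ about $u_0$, the function $f$ is holomorphic with $|f|\le2$, and we have $|m'-m-u_0|\le2^{a-1}$. Thus $C_*\lambda$ Taylor terms suffice, each a product of a function of $m$ and a function of $m'$. There are at most $C_*\lambda$ values of $a$, and $m=s$ gives one further term. It follows that, up to an error of norm at most $\delta'$,
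\[
 J_s^*(\hH-E-\cR^0)J_s=\sum_{i=1}^{i_0}A_i\otimes B_i,\qquad i_0\le C_*\lambda^c .
\]
The operators $A_i$ on $\cF_{<s}$ are explicit and independent of $J_s$. Each is a polynomial of degree at most four in the creation and annihilation operators of the orbitals, possibly multiplied by the parity operator, and compressed by the product of the $\Gamma_{s'}$. They therefore have polynomial norms and matrix product operator ranks. The unknown $r\times r$ matrices $B_i$ have polynomial norms as well.

To form the list, we run through all $r\le C_*$, all assignments of particle numbers, and all matrices $B_i$ whose entries lie on a grid with polynomial extent and inverse polynomial mesh. Entries that would violate particle number conservation are set to zero. For each choice, we take the Hermitian part of $\sum_iA_i\otimes B_i$ and add $3\delta'$. Since there are at most $C_*\lambda^c$ entries to choose, the list has quasi-polynomial length. For a sufficiently fine grid, one choice has rounding error at most $\delta'$, and the corresponding operator $G_s$ satisfies
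\[
 (1-\delta')J_s^*(\hH-E)J_s\le G_s\le(1+\delta')J_s^*(\hH-E)J_s+6\delta' .
\]
Together with \eqref{eq:lowen}, this gives \eqref{eq:adm}.
\end{proof}

\end{document}
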